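\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}
\newcommand{\bL}{\mathbb L}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
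\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}\newcommand{\DD}{\mathbb D}
\newcommand{\fM}{\mathfrak M}\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sd}{\mathrm{sd}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\virt}{\mathrm{virt}}\newcommand{\at}{\mathrm{at}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\gw}{\mathit{gw}}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}

\title{Virasoro constraints for self-dual complexes\\
and Donaldson invariants of types B, C and D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study homological enumerative invariants for orthogonal and symplectic groups, in the framework proposed by Bu. We prove that virtual classes of projective, quasi-smooth moduli stacks of self-dual complexes admitting a framing satisfy Virasoro constraints, and further constraints indexed by $H^*(X,\cO_X)$. The variety $X$ is any smooth projective variety, and strictly semistable objects are allowed.

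On a regular surface with $p_g>0$, we deduce closed formulae for the descendents of the point class and of all transcendental classes. These include the Gaussian factor of the Witten--Mari\~no--Moore formula. We also determine the homotopy type of the stack of all self-dual complexes on $X$. For a point, this proves Bu's conjecture that one obtains the spectra $\mathit{ko}$ and $\mathit{ksp}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The virtual class of a moduli space of sheaves can be recorded in the homology of the stack $\fM$ of all perfect complexes. This is the starting point of the wall-crossing theory of Gross--Joyce--Tanaka~\cite{GJT} and Joyce~\cite{Joy}. Bu~\cite{Bu23} proposed a counterpart for orthogonal and symplectic groups, with two ingredients:
\begin{itemize}
\item The homology of the stack $\fM^\sd$ of self-dual complexes on a smooth projective variety $X$. He showed that it is a twisted module for Joyce's vertex algebra $H_*(\fM;\bQ)$.
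\item Classes in this module that count semistable objects. On a surface, they are algebraic Donaldson invariants of types B, C and D.
\end{itemize}
Two questions remain, whatever the wall-crossing behaviour may be: what is this module, and what are these classes? In~\cite{Bu23}, the module is known only conjecturally when $X$ is a point, and no results on the classes are obtained for varieties.

\medskip
In type A, such classes are expected to satisfy \emph{Virasoro constraints}. These were found for stable pairs by Moreira--Oblomkov--Okounkov--Pandharipande~\cite{MOOP}. Bojko--Lim--Moreira~\cite{BLM} formulated a general conjecture and proved it for bundles on curves and for torsion-free sheaves on surfaces with $h^{1,0}=h^{2,0}=0$. See also Moreira~\cite{Mor} for Hilbert schemes, and Lim--Moreira~\cite{LM} for quivers. These proofs proceed by reduction to special moduli spaces.

On surfaces with $p_g>0$, physics makes sharper predictions. Witten~\cite{Wit} explained the rank two structure theorem of Kronheimer--Mrowka~\cite{KM} through the vacua of $\mathcal N=1$ gauge theory, and Mari\~no--Moore~\cite{MM} treated groups of higher rank. The vacua are described by Chebyshev polynomials~\cite{DS}. Each vacuum contributes a Gaussian factor in the classes of $H^2(X)$.

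\medskip
We obtain three results. The first, Theorem~\ref{thm-top}, identifies the module. For every $X$, there is a homotopy equivalence
\[
|\fM^\sd|\simeq|\fM|^{h\bZ_2}.
\]
We prove \cite[Conjecture~3.16]{Bu23}, which describes this space for a point. We also show that the algebraic and topological twisted modules agree for curves and surfaces, a question raised in \cite[\S8.2]{Bu23}.

The second, Theorem~\ref{thm-vir}, is our main result. For every even $k\ge0$ and every $\beta\in H^*(X,\cO_X)$, we define an explicit first-order operator $\mathsf L_k(\beta)$ on descendents, and prove
\[
\int_{[\cM]}\mathsf L_k(\beta)\,D=0\qquad\text{for all }D.
\]
Here $\cM$ is any moduli stack as in Situation~\ref{sit}. The case $\beta=1$ gives the Virasoro constraints of types B, C and D. The other operators have no counterpart in~\cite{BLM}. For $\beta\in H^2(X,\cO_X)$, they give a geometric form of the anomaly equations of Cachazo--Douglas--Seiberg--Witten~\cite{CDSW}, which were extended to orthogonal and symplectic groups in~\cite{KRS}.

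The third, Theorem~\ref{thm-surf}, concerns surfaces with $h^{0,1}=0$ and $p_g>0$. Put $N=n-2$ for orthogonal complexes of rank $n\ne2$, and $N=n+2$ for symplectic complexes of rank $n$. Set $S=\ch_2(\pt)/N$. In integrals of descendents of $H^2(X)$ and $H^4(X)$, we have
\[
\ch_{2i}(\pt)=N\,S^i/(i!)^2\qquad(i>0).
\]
Moreover, the descendents $\ch_{2i}(t)$ and $\ch_{2j}(t')$ of transcendental classes obey Wick's theorem, with covariance
\[
-\frac{2\,(t\cdot t')\,S^{i+j-1}}{(i+j-1)\,\bigl((i-1)!\,(j-1)!\bigr)^2}.
\]
This holds for every second Chern class and every polarization. It reduces the whole class $[\cM]$ to integrals of $S$ and of descendents of divisors.

\medskip
The main theorem is proved without wall-crossing. Following Kapranov~\cite{Kap} and Markarian~\cite{Mar}, we regard Hodge cohomology classes on $\cM$ as functions of a skew-adjoint endomorphism $\varphi$ of the universal complex. The constraints say that a divergence along the vector field $\beta\varphi^{k+1}$ has integral zero. The idea of using such changes of variables comes from matrix models and from~\cite{CDSW}. We prove the required divergence theorem for virtual classes, and use the Grothendieck--Springer resolution to handle strictly semistable objects.

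When such objects exist, our classes are defined using flags, in the spirit of Mochizuki~\cite{Moc} and Joyce, and may depend on auxiliary choices. Our results hold for all choices. We do not prove the wall-crossing formula of \cite[Conjecture~6.4]{Bu23}, and we do not evaluate the remaining integrals of descendents of divisors.

\medskip
After the preliminaries of \S\ref{s-back}, we describe the module in \S\ref{s-top}, state the constraints in \S\ref{s-vir}, and apply them to surfaces in \S\ref{s-surf}. Appendices~\ref{a-top} and~\ref{a-vir} contain the proofs of Theorems~\ref{thm-top} and~\ref{thm-vir}.

\subsection*{Conventions}
\begin{itemize}
\item We work over $\bC$. The variety $X$ is connected, smooth and projective, of dimension $m$.
\item Stacks, fibre products and functors on complexes are derived. The Koszul sign rule applies throughout.
\end{itemize}

\section{Background material}\label{s-back}

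\subsection{Self-dual complexes}

Fix a shifted line bundle $L$ on $X$ and a sign $\epsilon$. A \emph{self-dual complex} is a perfect complex $E$ with a non-degenerate $\epsilon$-symmetric pairing $E\otimes E\to L$. If $L=\cO_X$, it is called \emph{orthogonal} for $\epsilon=1$ and \emph{symplectic} for $\epsilon=-1$. The moduli stack is $\fM^\sd=\fM^{h\bZ_2}$, as in \cite[\S8.1]{Bu23}.

Let $\cE$ be the universal complex on $X\times\fM^\sd$, and put $A=R\Gamma(X,\mathcal End\,\cE)$. This is an algebra on $\fM^\sd$, with an anti-involution $*$ given by taking adjoints. The shifted tangent complex $\mathbb T[-1]$ is the summand of $A$ on which $*=-1$.

\subsection{Topological realization}\label{ss-real}

The realization $|{-}|$ of presheaves on affine $\bC$-schemes of finite type has the following properties~\cite[\S3]{Bla},~\cite{DI}.
\begin{itemize}
\item It preserves colimits and finite products, and inverts $\bA^1$-homotopy equivalences.
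\item It inverts any map that is an equivalence on the stalks at henselizations of smooth varieties at closed points.
\end{itemize}
It therefore extends to connective spectra, where it preserves colimits and commutes with $\Omega^\infty$.

Let $k(R)$ be the connective $K$-theory spectrum of $X_R$. By \cite[Theorem~4.21]{Bla}, we have $|\fM|\simeq\Omega^\infty|k|$. Its homotopy groups are the semi-topological $K$-groups $K^{\mathrm{st}}_*(X)$ of Friedlander--Walker~\cite{AH}.

\subsection{Functions and vector fields}\label{ss-fun}

\begin{definition}
Let $\cG$ be a stack with perfect cotangent complex $\bL$, possibly relative to a base. Put $\fg=\bL^\vee[-1]$, so that $\Sym^j\fg^\vee=\wedge^j\bL[j]$.

A \emph{function of weight $j$} is an element of $H^*(\cG,\Sym^j\fg^\vee)$. A \emph{vector field of weight $k$} is an element of $H^*(\cG,\Sym^{k+1}\fg^\vee\otimes\fg)$. We write both as polynomials in a variable $\varphi\in\fg$.

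Let $\partial\colon\Sym^j\fg^\vee\to\fg^\vee\otimes\Sym^{j-1}\fg^\vee$ be differentiation in $\varphi$. Put $\xi(f)=\langle\xi,\partial f\rangle$ and $\dv\xi=\tr(\partial\xi)$. The Leibniz rule gives
\begin{equation}\label{eq-leib}
\dv(\xi\cdot f)=\xi(f)+(\dv\xi)\,f.
\end{equation}
\end{definition}

The Atiyah class of a perfect complex $F$ is an endomorphism $\at$ of $F\otimes\Sym\fg^\vee$ of weight one. Its Chern character is the function $\tr e^{\at}$. On a smooth Deligne--Mumford stack with projective coarse space, we identify functions with complex cohomology classes, normalized so that Chern characters agree.

On $X\times\cG$, the Atiyah class is a sum of two commuting terms, the first of which we call $\at_X$. For $W$ perfect on $\cG$ and $f\colon F\to F\otimes W$, we have
\begin{equation}\label{eq-rr}
\tr R\Gamma(X,f)=\int_X\td(X)\,\tr(f e^{\at_X})\quad\text{in }H^*(\cG,W).
\end{equation}
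This is the Riemann--Roch theorem in Hochschild homology~\cite{Mar,Ram}. It expresses an equality of two morphisms $\cO_\Delta\to\Delta_*\omega_X[m]$ on $X\times X$, so it holds over any base $\cG$.

For $\cE$, the second term of the Atiyah class is $\varphi$ itself, acting through $\fg\subset A$; see \cite[Appendix~A]{STV}. Hence
\begin{equation}\label{eq-P}
\ch(\cE)=\sum_{j\ge0}\frac{P_j}{j!},\qquad P_j=\tr(e^{\at_X}\varphi^j),
\end{equation}
where $P_j$ is a function of weight $j$ with values in $H^*(X;\bC)$.

\section{The homology of the moduli stack}\label{s-top}

\begin{theorem}\label{thm-top}
\leavevmode
\begin{enumerate}
\item For all $X,L,\epsilon$, the natural map $|\fM^\sd|\to|\fM|^{h\bZ_2}$ is an equivalence. In particular, direct sum makes $|\fM^\sd|$ an infinite loop space.
\item If $X$ is a point and $L=\cO$, the associated connective spectrum is $\mathit{ko}$ for $\epsilon=1$, and $\mathit{ksp}$ for $\epsilon=-1$.
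\item If $m\le2$ and $L=\cO_X$, the natural map from $|\fM^\sd|$ to $\Map(X,\mathrm{BO}\times\bZ)$, or respectively $\Map(X,\mathrm{BSp}\times\bZ)$, is an equivalence.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{a-top}. For $\gamma\in H^*(X;\bC)$, the \emph{descendent} $\ch_i(\gamma)$ is the class $\int_X\gamma\ch_i(\cE)\in H^*(\fM^\sd;\bC)$.

\begin{corollary}\label{cor-top}
For all $X,L,\epsilon$, we have
\[
H_*(\fM^\sd;\bQ)\simeq\bQ[\pi_0|\fM^\sd|]\otimes\Sym\bigl(K^{\mathrm{st}}_{>0}(X)_\bQ^{\bZ_2}\bigr).
\]
If $m\le2$ and $L=\cO_X$, the classes $\ch_{2i}(\gamma)$ generate the complex cohomology of each component.
\end{corollary}

\begin{proof}
The first statement follows from the Milnor--Moore theorem and~\eqref{eq-rat}. The second follows from part~(iii) and the computation of the cohomology of the mapping spaces in \cite[\S8.2]{Bu23}.
\end{proof}

\section{Enumerative invariants}\label{s-vir}

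\subsection{The classes}

\begin{situation}\label{sit}
Let $\cM\subset\fM^\sd$ be an open substack of finite type with the following properties.
\begin{enumerate}
\item It is a quasi-smooth Artin stack with affine diagonal, of virtual dimension $d$.
\item Its truncation has a projective good moduli space $M$. Some line bundle $\cL$ on $\cM$ restricts to the pullback of an ample line bundle on $M$.
\item There is a \emph{framing}: a perfect complex $\kappa$ on $X$ such that $\cV=R\Gamma(X,\cE\otimes\kappa)$ is a vector bundle, of rank $v$ say, on which all automorphism groups act faithfully.
\end{enumerate}
\end{situation}

Semistable orthogonal or symplectic bundles on a curve are an example, with $\kappa$ a sufficiently positive line bundle. Surfaces are treated in Lemma~\ref{lem-surf}.

\begin{construction}\label{cons}
Let $\pi\colon\cF\to\cM$ be the bundle of complete flags in $\cV$. Each stabilizer of $\cF$ maps to $\Gm^v$ by acting on the graded pieces. Only finitely many images occur, since $\cF$ has finite type. Choose a character $\lambda$ of $\Gm^v$ that has infinite order on every infinite image, and whose line bundle $\cL_\lambda$ is $\pi$-ample.

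The frame bundle of $\cV$ over the truncation is an algebraic space, and is affine over $M$ by Serre's criterion~\cite{Alp}. Thus geometric invariant theory over $M$ defines an open $\cL_\lambda$-semistable locus $\cF^\lambda\subset\cF$, with a good quotient projective over $M$.

The stabilizer of a closed semistable orbit is reductive and preserves a flag, so it embeds in $\Gm^v$. The character $\lambda$ has finite order on it, so it is finite. Hence $\cF^\lambda$ is a proper quasi-smooth Deligne--Mumford stack. For $a\gg0$, a power of $\cL_\lambda\otimes\cL^a$ descends to an ample line bundle on its coarse space. Using the virtual class of~\cite{BF}, define
\[
[\cM]=[\cM]^{\kappa,\lambda}=\frac1{v!}\,\pi_*\bigl(e(T_\pi)\cap[\cF^\lambda]_\virt\bigr)\in H_{2d}(\fM^\sd;\bQ).
\]
\end{construction}

Over an open subset of $M$ where stabilizers are finite, every flag is semistable. The flag variety has Euler characteristic $v!$, so the construction gives the usual virtual class there. In particular, $[\cM]=[\cM]_\virt$ if $\cM$ is Deligne--Mumford.

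\subsection{The constraints}

\begin{definition}
Let $\DD$ be the free graded-commutative $\bC$-algebra on symbols $p_j(\gamma)$ for $j\ge0$, linear in $\gamma\in H^*(X;\bC)$ and of the same parity as $\gamma$. As in~\cite{BLM}, we map it to $H^*(\fM^\sd;\bC)$ by
\[
p_j(\gamma)\longmapsto j!\,\ch_{j+m-a}(\gamma)\qquad\text{for }\gamma\in H^{a,b}(X).
\]
Define $P_j\in H^*(X)\otimes\DD$ by $\int_X\gamma P_j=p_j(\gamma)$, in agreement with~\eqref{eq-P}. Let $\psi^r$ act on $H^{a,b}(X)\otimes\DD$ by $r^a$.

For even $k\ge0$ and homogeneous $\beta\in H^*(X,\cO_X)$, let $\mathsf R_k(\beta)$ be the derivation of $\DD$, of the parity of $\beta$, given by
\[
\mathsf R_k(\beta)\,p_j(\gamma)=j\,p_{j+k}(\beta\gamma).
\]
Put $\mathsf L_k(\beta)=\mathsf R_k(\beta)+\mathsf T_k(\beta)$, where the second term is multiplication by
\begin{equation}\label{eq-T}
\mathsf T_k(\beta)=\frac12\int_X\beta\td(X)\Bigl(\sum_{a+b=k}P_a\cdot\psi^{-1}P_b-\epsilon\ch(L)\,\psi^{-2}P_k\Bigr).
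\end{equation}
\end{definition}

\begin{theorem}\label{thm-vir}
In Situation~\ref{sit}, for every choice of $\kappa$ and $\lambda$, we have
\[
\int_{[\cM]}\mathsf L_k(\beta)\,D=0
\]
for all even $k\ge0$, all $\beta\in H^*(X,\cO_X)$ and all $D\in\DD$.
\end{theorem}

The proof is in Appendix~\ref{a-vir}.

\section{Orthogonal and symplectic bundles on surfaces}\label{s-surf}

\subsection{The moduli stacks}

Let $(X,H)$ be a polarized surface, and take $L=\cO_X$. Let $\mathcal A$ be the category generated under extensions by the slope-stable vector bundles of slope zero and the objects $\cO_x[-1]$. It is preserved by duality. Up to a shift, it is the category of Bridgeland semistable objects of phase one on the vertical wall~\cite{Taj}.

Let $\cM$ be an open and closed substack of the stack of self-dual objects of $\mathcal A$ with a fixed Chern character of rank $n>0$. These stacks compactify the moduli of slope-semistable orthogonal or symplectic bundles, in the manner of Uhlenbeck.

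\begin{lemma}\label{lem-surf}
The stack $\cM$ satisfies the conditions of Situation~\ref{sit}.
\end{lemma}

\begin{proof}
The Ext groups between the generators of $\mathcal A$ lie in degrees $0,1,2$. The same then holds for all its objects, which gives~(i).

By Tajakka~\cite{Taj}, the stack of objects of $\mathcal A$ with the given Chern character has finite type, and has a projective good moduli space polarized by a determinant line bundle. By Bu~\cite{Bu25}, its $\bZ_2$-fixed stack has a proper good moduli space. The forgetful morphism is affine. The induced map of good moduli spaces is therefore affine and proper, hence finite. Determinant line bundles are defined on the derived stack, so (ii) follows.

For~(iii), take three sections of $\cO(2aH)$ without common zeros. Their Koszul complex gives exact sequences of vector bundles
\begin{gather*}
0\to\cO(-3aH)\to\cO(-aH)^{3}\to\kappa_0\to0,\\
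0\to\kappa_0\to\cO(aH)^{3}\to\cO(3aH)\to0.
\end{gather*}
The bundles $F$ occurring as Jordan--H\"older factors of points of $\cM$ form a bounded family. For $a\gg0$, Serre vanishing and duality give $H^0(F\otimes\kappa_0)=H^2(F\otimes\kappa_0)=0$, while $\chi(F\otimes\kappa_0)<0$. Thus, for $\kappa=\kappa_0[1]$, the functor $R\Gamma(-\otimes\kappa)$ sends each such $F$, and each $\cO_x[-1]$, to a non-zero vector space in degree zero. It is exact and faithful on the category they generate.
\end{proof}

\subsection{Computing the invariants}

Write $H^2(X;\bC)=\mathrm{NS}_\bC\oplus T_\bC$, where $T$ is the transcendental lattice. Put $\langle D\rangle=\int_{[\cM]}D$. Odd Chern characters of $\cE$ vanish by self-duality. Let $\DD_+$ be the polynomial algebra on the $\ch_{2i}(\gamma)$ with $i>0$ and $\gamma\in H^2\oplus H^4$. Let $\DD_{\mathrm{alg}}$ be its subalgebra with $\gamma\in\mathrm{NS}_\bC\oplus H^4$.

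\begin{theorem}\label{thm-surf}
Suppose that $h^{0,1}(X)=0$ and $p_g(X)>0$, and that $N=n-2\epsilon$ is non-zero. Put $S=\ch_2(\pt)/N$.
\begin{enumerate}
\item For all $i>0$ and $D\in\DD_+$,
\[
\langle\ch_{2i}(\pt)\,D\rangle=\frac{N}{(i!)^2}\,\langle S^iD\rangle .
\]
\item For all $t_1,\dots,t_r\in T_\bC$ and $D\in\DD_{\mathrm{alg}}$,
\[
\Bigl\langle\exp\Bigl(\sum_i\ch_{2i}(t_i)\Bigr)D\Bigr\rangle=
\Bigl\langle\exp\Bigl(-\sum_{i,j}\frac{(t_i\cdot t_j)\,S^{i+j-1}}{(i+j-1)\bigl((i-1)!\,(j-1)!\bigr)^2}\Bigr)D\Bigr\rangle.
\]
\item If $\cM$ lies in one component of $\fM^\sd$, then $[\cM]$ is determined by the integrals of polynomials in $S$ and the $\ch_{2i}(\gamma)$ with $\gamma\in\mathrm{NS}(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $b_0=1$ and $b_i=p_{2i}(\pt)/N$ for $i>0$. Define $s_i$ by
\[
s(w)=\sum_is_iw^i=\Bigl(\sum_ib_iw^i\Bigr)^{-1}.
\]

\emph{Step 1: a Wick rule.} Let $\beta\in H^{0,2}(X)$. Only the components of the $P_j$ in $H^{0,0}(X)$ and $H^{2,0}(X)$ contribute to~\eqref{eq-T}. In cohomology, we obtain
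\[
\mathsf T_{2l}(\beta)=\sum_{a=0}^lp_{2l-2a}(\pt)\,p_{2a}(\beta)-2\epsilon\,p_{2l}(\beta)
=N\sum_{a=0}^lb_{l-a}\,(2a)!\,\ch_{2a+2}(\beta).
\]
The derivation $\mathsf R_{2l}(\beta)$ kills the $b_i$. For $\gamma\in H^2(X)$, it sends $\ch_{2j}(\gamma)$ to $N(\beta\cdot\gamma)\,b_{j+l}/(2j-1)!$.

Apply Theorem~\ref{thm-vir} to $\mathsf L_{2l}(\beta)(s_{i-1-l}D)$, and sum over $0\le l<i$. The result is
\begin{equation}\label{eq-wick}
\langle\ch_{2i}(\beta)\,D\rangle=\langle\partial_{i,\beta}D\rangle\qquad(i>0,\ D\in\DD_+).
\end{equation}
Here $\partial_{i,\beta}$ is the derivation that kills point descendents and sends $\ch_{2j}(\gamma)$, for $\gamma\in H^2(X)$, to $(\beta\cdot\gamma)\,C_{ij}$, where
\begin{equation}\label{eq-C}
C_{ij}=-\frac1{(2i-2)!\,(2j-1)!}\sum_{a=0}^{i-1}s_a\,b_{i+j-1-a}.
\end{equation}

\emph{Step 2: rationality.} Equation~\eqref{eq-wick} makes sense for every $\beta\in H^2(X;\bC)$. Since $[\cM]$ is a rational class, the set of $\beta$ for which it holds for all $i,D$ is a subspace defined over $\bQ$. This subspace contains $H^{0,2}(X)$. By the Lefschetz $(1,1)$-theorem, it contains $T_\bC$.

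\emph{Step 3: symmetry.} Let $I\subset\bC[b_1,b_2,\dots]$ be the ideal of those $f$ with $\langle fD\rangle=0$ for all $D\in\DD_{\mathrm{alg}}$. The same vanishing then holds for $D\in\DD_+$, because \eqref{eq-wick} removes transcendental descendents one at a time.

As $p_g>0$, there is $t\in T_\bC$ with $t^2=1$. Evaluate $\langle\ch_{2i}(t)\ch_{2j}(t)D\rangle$ by~\eqref{eq-wick} in both orders, for $D\in\DD_{\mathrm{alg}}$. This shows that $C_{ij}\equiv C_{ji}$ modulo $I$. Now
\[
C_{1j}=-\frac{b_j}{(2j-1)!},\qquad C_{j1}=\frac{s_j}{(2j-2)!},
\]
so $b_j\equiv(1-2j)s_j$. Equivalently, $1/s\equiv s-2ws'$. The series $y=s^2$ thus satisfies $y-wy'\equiv1$, and is linear in $w$ modulo $I$. Since $b_1=2S$, we get $y\equiv1-4Sw$. Hence $b_j\equiv\binom{2j}{j}S^j$, which is~(i).

With these values, induction on $i$ with $i+j$ fixed gives
\[
\sum_{a=0}^{i-1}s_a\,b_{i+j-1-a}\equiv\frac{j\,b_j\,b_{i-1}}{i+j-1}.
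\]
Indeed, replacing $(i,j)$ by $(i+1,j-1)$ adds $-b_ib_{j-1}/(2i-1)$ to both sides. Substituting in~\eqref{eq-C}, we find
\[
C_{ij}\equiv-\frac{2\,S^{i+j-1}}{(i+j-1)\bigl((i-1)!\,(j-1)!\bigr)^2}.
\]
Iterating~\eqref{eq-wick} replaces $\exp\sum_i\ch_{2i}(t_i)$ by $\exp\frac12\sum_{i,j}(t_i\cdot t_j)C_{ij}$. This proves~(ii).

\emph{Step 4: descendents of $1$.} By~\eqref{eq-T}, the class $\mathsf T_{2l}(1)$ equals $N\sum_{a\le l}b_{l-a}\,p_{2a}(1)$ plus an element of $\DD_+$. The derivation $\mathsf R_{2l}(1)$ preserves $\DD_+$ and the span of the $p_{2j}(1)$. So the constraint for $\mathsf L_{2l}(1)D$ expresses $\langle p_{2l}(1)D\rangle$ through integrals with fewer descendents of $1$, or with equally many and a smaller sum of indices. By induction, all integrals reduce to $\DD_+$. Part~(iii) now follows from (i), (ii) and Corollary~\ref{cor-top}.
\end{proof}

\begin{example}
Let $\mu(\gamma)=-\ch_2(\gamma)$ be the Donaldson class. Part~(ii) gives
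\[
\langle e^{\mu(t)}D\rangle=\bigl\langle e^{\,t^2\mu(\pt)/(n-2\epsilon)}D\bigr\rangle\qquad(t\in T_\bC,\ D\in\DD_{\mathrm{alg}}).
\]
For $\mathrm{Sp}(2)=\mathrm{SL}(2)$, the exponent is $t^2\mu(\pt)/4$. At the value $\mu(\pt)=2$, this is the factor $e^{t^2/2}$ of Kronheimer--Mrowka~\cite{KM}.
\end{example}

\appendix

\section{Proof of Theorem~\ref{thm-top}}\label{a-top}

\subsection{Comparison with Hermitian $K$-theory}

We adapt Blanc's proof of $|\fM|\simeq\Omega^\infty|k|$. Let $\mathcal B_R$ be the category of bounded complexes of vector bundles on $X_R$, with its duality and its quasi-isomorphisms. Let $\mathsf S_j(R)$ be the classifying space of quasi-isomorphisms in Waldhausen's category $S_j\mathcal B_R$, formed with degreewise split inclusions. Let $\mathsf Q_j(R)$ be the corresponding space of non-degenerate self-dual objects of $S_{2j+1}\mathcal B_R$. Such an object is a self-dual complex with an isotropic flag of length $j$. As $2$ is invertible, $\mathsf Q_0\simeq\fM^\sd$; see \cite[Appendix~B]{CDH}.

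By Schlichting's definition~\cite{Sch10,Sch17}, the connective Grothendieck--Witt spectrum $\gw(R)$ of $X_R$ lies in a fibre sequence
\begin{equation}\label{eq-gw}
\Omega^\infty\gw\longrightarrow\operatorname{colim}\mathsf Q_\bullet\longrightarrow\operatorname{colim}\mathsf S_\bullet .
\end{equation}

\begin{lemma}\label{lem-gw}
The natural map $|\fM^\sd|\to\Omega^\infty|\gw|$ is an equivalence.
\end{lemma}

\begin{proof}
The middle term of~\eqref{eq-gw} is group-like, since its $\pi_0$ is the Witt group. The last term is connected. Thus \eqref{eq-gw} comes from a cofibre sequence of connective spectra, and remains a fibre sequence after realization.

Up to equivalence of categories, an object of $S_{2j+1}\mathcal B_R$ is a sum $\bigoplus_{i=-j}^jE_i$ with a triangular differential, and morphisms are triangular matrices. Multiply the $(i,i')$ entry of every differential and every morphism by $t^{|i-i'|}$. This defines a functor to $S_{2j+1}\mathcal B_{R[t]}$ that commutes with duality and preserves quasi-isomorphisms. It is the identity at $t=1$ and the associated graded at $t=0$. The same construction applies to $S_j\mathcal B_R$. Therefore
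\[
|\mathsf Q_j|\simeq|\fM|^j\times|\fM^\sd|,\qquad|\mathsf S_j|\simeq|\fM|^j.
\]
The fibres of $|\mathsf Q_j|\to|\mathsf S_j|$ are copies of $|\fM^\sd|$. Each face map acts on them by the identity or by adding a hyperbolic object. The latter is an equivalence because $|\fM|$ is group-like. By \cite[Proposition~1.6]{Seg}, the fibre of the map of colimits is $|\fM^\sd|$ as well.
\end{proof}

\subsection{Homotopy fixed points}

For a spectrum $F$ with a $\bZ_2$-action, let $h(F)$ be the connective cover of $F^{h\bZ_2}$. Let $O$ be the henselization of a smooth variety at a closed point. We use two theorems.
\begin{itemize}
\item For $R=\bC$ and $R=O$, the map $\gw(R)\to h(k(R))$ is an equivalence~\cite[Theorem~2.4]{BKSO}. The hypotheses hold because $X_R$ is noetherian of finite dimension and has an ample line bundle, and its residue fields contain $\bC$ and have bounded cohomological dimension.
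\item The map $k(\bC)\to k(O)$ is an equivalence modulo $2$. This is rigidity~\cite{HY}, applied to the theory $K(X\times-)$.
\end{itemize}

\begin{proof}[Proof of \textup{(i)}]
Let $\bar k$ and $\overline{\gw}$ be the cofibres of the maps from the constant presheaves $k(\bC)$ and $\gw(\bC)$ to $k$ and $\gw$. These maps split at each $O$. By the two theorems, the maps
\[
\bar k\longrightarrow\bar k[\tfrac12],\qquad\overline{\gw}\longrightarrow h(\bar k[\tfrac12])
\]
are equivalences at each $O$. On connective spectra with $2$ inverted, $h$ is a direct summand of the identity, so it commutes with stalks and with realization. By \S\ref{ss-real}, it follows that $2$ is invertible on $|\bar k|$, and that $|\overline{\gw}|\simeq|\bar k|^{h\bZ_2}$.

Now compare the two cofibre sequences
\begin{gather*}
\gw(\bC)\longrightarrow|\gw|\longrightarrow|\overline{\gw}|,\\
k(\bC)^{h\bZ_2}\longrightarrow|k|^{h\bZ_2}\longrightarrow|\bar k|^{h\bZ_2}.
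\end{gather*}
The comparison map is a connective cover on the left and an equivalence on the right. It is therefore a connective cover in the middle. Apply $\Omega^\infty$ and Lemma~\ref{lem-gw}.
\end{proof}

The ring $W(\bC)=\bZ/2$ acts on the Tate spectrum of $k(\bC)$, so that spectrum is rationally trivial. The Tate spectrum of $|\bar k|$ vanishes. Hence the norm map of $|k|$ is a rational equivalence, and
\begin{equation}\label{eq-rat}
\pi_*|\fM^\sd|\otimes\bQ\simeq K^{\mathrm{st}}_*(X)_\bQ^{\bZ_2}.
\end{equation}

\begin{proof}[Proof of \textup{(ii)}]
When $X$ is a point, $\gw(R)$ is the group completion of the groupoid of non-degenerate $\epsilon$-symmetric vector bundles on $\Spec R$; see \cite[Appendix~A]{Sch17}. Realization commutes with group completion, and sends the stack $BG$ to the space $BG(\bC)$. Passing to maximal compact subgroups, we see that $|\gw|$ is the group completion of $\coprod_n\mathrm{BO}(n)$ or $\coprod_n\mathrm{BSp}(2n)$ under block sum. This is $\mathit{ko}$ or $\mathit{ksp}$.
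\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
The universal complex gives an equivariant map
\[
f\colon|\fM|\longrightarrow\Map(X,|\mathsf{Perf}|)\simeq\Map(X,\mathrm{BU}\times\bZ).
\]
By~(i) for $X$ and for a point, and by~(ii), the map in question is $f^{h\bZ_2}$.

For $m\le2$, the map $f$ is injective on $\pi_0$ and bijective on higher homotopy groups~\cite[\S3]{FHW}. It is thus an inclusion of components. A topological $K$-theory class on $X$ is determined by its rank and Chern classes, and is algebraic if its $c_1$ is. A class fixed by duality has $2c_1=0$, so it is algebraic by the Lefschetz $(1,1)$-theorem. Every invariant component therefore lies in the image of $f$, and $f^{h\bZ_2}$ is an equivalence.
\end{proof}

\section{Proof of Theorem~\ref{thm-vir}}\label{a-vir}

If $d<0$, then $[\cM]=0$. We assume from now on that $d\ge0$.

\subsection{Linear algebra}

Perfect complexes of Tor-amplitude $[-1,0]$ and rank $d$ are classified by a smooth stack. It is covered by the spaces of linear maps $\delta\colon\bC^a\to\bC^{a+d}$. The universal complex $\bL$ is the sheaf $\operatorname{coker}\delta$, which is locally free on a dense open set. Wedging with $\wedge^a\delta$ defines a map
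\[
c\colon\wedge^d\bL\longrightarrow\det\bL
\]
that is the identity on this open set. The source is connective and the target is a torsion-free sheaf. So this property determines $c$ up to contractible choice, and the local maps glue.

By pullback, $c$ is defined for every such complex on a derived stack, and so for the cotangent complex of a quasi-smooth Deligne--Mumford stack. For complete intersections, it is the classical fundamental class map; compare~\cite{Lip}. We extend it by zero to weights other than $d$.

\begin{lemma}\label{lem-c}
\leavevmode
\begin{enumerate}
\item On a quasi-smooth Deligne--Mumford stack over any base, $c(\dv\xi)=0$ for every vector field $\xi$.
\item Let $\bL\to\bL'\to Q$ be an exact triangle, with $Q$ a vector bundle of rank $r$. Then $c(\alpha\wedge\eta)=c(\alpha)\otimes\bar\eta$ on $\wedge^d\bL\otimes\wedge^r\bL'$, where $\bar\eta$ is the image of $\eta$ in $\det Q$.
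\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), it suffices to show that the composite
\[
\wedge^{d+1}\bL\xrightarrow{\ \partial\ }\bL\otimes\wedge^d\bL\xrightarrow{1\otimes c}\bL\otimes\det\bL
\]
vanishes in the universal case. There the target is a sheaf, so we may check this locally on $H^0$. The image of $w_0\wedge\dots\wedge w_d$ is represented by
\[
\sum_i(-1)^i\det(w_0,\dots,\widehat{w_i},\dots,w_d,\delta)\,w_i.
\]
By Cramer's rule, this lies in the image of $\delta$.

For~(ii), the stack of such triangles is smooth, since $Q^\vee\otimes\bL[1]$ lies in negative degrees. The two maps have connective source and invertible target. They agree on the dense open set where $\bL$ is locally free, so they agree.
\end{proof}

\subsection{Virtual integrals}

We now show that virtual integrals factor through $c$. Fix $q\ge0$. Let $R=\bC\oplus\bC u$, with $u^2=0$ and $u$ in cohomological degree $-q$. Put $B=\Spec R$. A subscript $0$ denotes the fibre over $\Spec\bC\to B$.

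\begin{proposition}\label{prop-int}
Let $\cG\to B$ be quasi-smooth of relative dimension $d$. Suppose there is a closed immersion $i\colon\cG\to Y\times B$, where $Y$ is a smooth proper Deligne--Mumford quotient stack with projective coarse space. Then there is an $R$-linear map
\[
\rho\colon R\Gamma(\cG,\det\bL_{\cG/B})[d]\longrightarrow R
\]
with the following property. For every smooth projective variety $Z$, every $\gamma\in H^*(Z;\bC)$ and every perfect complex $F$ on $Z\times\cG_0$,
\begin{equation}\label{eq-int}
\rho_0\,c\Bigl(\int_Z\gamma\ch(F)\Bigr)=\int_{[Z]\times[\cG_0]_\virt}\gamma\ch(F).
\end{equation}
The left side uses the Chern character of \S\ref{ss-fun}, and the right side the topological one.
\end{proposition}

\begin{proof}
The immersion $i$ is quasi-smooth. Let $p\colon\mathcal N\to\cG$ be its normal bundle, of rank $r=\dim Y-d$. Let $\cD\to B\times\bA^1$ be the deformation to the normal bundle~\cite{KR}. It is quasi-smooth of relative dimension $\dim Y$ and is $\Gm$-equivariant. It contains $\cG\times\bA^1$ as a quasi-smooth closed substack. Its fibres at $t=1$ and $t=0$ are $Y\times B$ and $\mathcal N$.

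The relative dualizing complex of $\cD$ is $\det\bL[\dim Y]$. To see this, embed $\cD$ in a vector bundle over $Y\times B\times\bA^1$. For a quasi-smooth closed immersion $j$, the invertible complex $j^!\cO$ deforms equivariantly to the shifted determinant of the normal bundle. An equivariant family of line bundles over $\bA^1$ identifies its fibres at $0$ and $1$.

Since $\cG$ is proper, Grothendieck duality \cite[\S6.4]{Lur} gives an equivariant $R[t]$-linear trace
\[
\tau\colon R\Gamma_{\cG\times\bA^1}(\cD,\det\bL)[\dim Y]\longrightarrow R[t].
\]
We normalize it to be integration over $Y$ at $t=1$.

Let $\vartheta\in H^r_\cG(\mathcal N,\wedge^r\bL_{\mathcal N/B})$ be the Thom class, pulled back from $[\bA^r/\GL_r]$. The Chern character with supports of the structure sheaf of the zero section is $\vartheta\cdot\td(\mathcal N)^{-1}$. This can be checked on $[\bA^r/\GL_r]$. There, the weights of the centre show that Hodge cohomology with supports at the origin is free on $\vartheta$ over that of $B\GL_r$. Forgetting supports is thus injective, and the Koszul complex gives the formula.

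Let $\bar\vartheta$ be the image of $\vartheta$ in $H^r_\cG(\mathcal N,\det\bL_{\mathcal N/\cG})$, and define
\[
\rho(a)=\tau|_{t=0}\,(p^*a\otimes\bar\vartheta).
\]

Push the constant family $F$ forward from $Z\times\cG_0\times\bA^1$ to $Z\times\cD_0$. The result is perfect and equivariant. Its endomorphism complex is supported on $Z\times\cG_0\times\bA^1$, so its Chern character relative to $\bA^1$ has these supports. Multiply it by $\gamma$, integrate over $Z$, and apply $c$ and $\tau_0$. We obtain a $\Gm$-invariant polynomial in $t$, that is, a constant.

At $t=0$, Lemma~\ref{lem-c}(ii) shows that this constant is
\[
\rho_0\,c\Bigl(\int_Z\gamma\ch(F)\td(\mathcal N)^{-1}\Bigr).
\]
At $t=1$, it is
\[
\int_{Z\times Y}\gamma\ch(i_*F)=\int_{[Z]\times[\cG_0]_\virt}\gamma\ch(F)\td(\mathcal N)^{-1},
\]
by Riemann--Roch for quasi-smooth closed immersions \cite[\S3]{Kha}. Up to any given degree, $\td(\mathcal N)$ is the Chern character of a universal rational combination of tensor bundles of $\mathcal N$. Tensoring $F$ with this combination gives~\eqref{eq-int}.
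\end{proof}

\begin{lemma}\label{lem-emb}
The derived stack $\cF^\lambda$ has a closed immersion into a stack $Y$ as in Proposition~\ref{prop-int}.
\end{lemma}

\begin{proof}
Choose a line bundle $\cH$ on $\cF^\lambda$ that descends to a very ample line bundle on the coarse space. Put $G=\GL_v\times\Gm$. Let $P$ be the $G$-torsor of frames of $\cV$ and $\cH$ over the truncation. It is affine over the punctured cone on the coarse space, and its algebra is generated by finitely many $\GL_v$-isotypic components.

For $a\gg0$, take all sections of $\cH^a$, of $\cH^{a+1}$, and of the corresponding finitely many tensor bundles of $\cV$ twisted by $\cH^a$. They give an equivariant map from $P$ to a representation $W$ of $G$. It is a closed immersion into the open set where the sections of $\cH^a$ do not all vanish. Orbits in $P$ are closed and have finite stabilizers, so the image lies in the stable locus $W^{\mathrm s}$ for the character defining $\cH$.

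The structure sheaf of $\cF^\lambda$ has finitely many non-zero homotopy sheaves. By Serre vanishing, our sections lift to $\cF^\lambda$ when $a\gg0$. This gives an immersion into $[W^{\mathrm s}/G]$. That stack immerses into a suitable $Y$ by \cite[Theorem~5.3]{Kre}. The composite is closed because $\cF^\lambda$ is proper.
\end{proof}

\subsection{The vector field}

Fix $\beta\in H^q(X,\cO_X)$ and an even $k\ge0$. The element $\beta$ of $A$ is central and self-adjoint. Hence $\varphi\mapsto\beta\varphi^{k+1}$ takes values in the skew-adjoint summand $\fg\subset A$. It defines a vector field $\xi$ of weight $k$ on $\cM$. We regard elements of $\DD$ as functions on $\cM$, using~\eqref{eq-P}.

\begin{lemma}\label{lem-xi}
We have $\xi(D)=\mathsf R_k(\beta)D$ for all $D\in\DD$, and $\dv\xi=\mathsf T_k(\beta)$.
\end{lemma}

\begin{proof}
The Leibniz rule applied to~\eqref{eq-P} gives $\xi(P_j)=j\beta P_{j+k}$. This is the first statement.

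The derivative $\partial\xi$ is the restriction to $\fg$ of the operator
\[
\Theta(\sigma)=\beta\sum_{a+b=k}\varphi^a\sigma\varphi^b
\]
on $A$, which commutes with $*$. Hence $\dv\xi=\frac12\bigl(\tr\Theta-\tr(\Theta\circ*)\bigr)$. Applying~\eqref{eq-rr} to $\cE\otimes\cE^\vee$ gives
\[
\tr\Theta=\int_X\beta\td(X)\sum_{a+b=k}P_a\cdot\psi^{-1}P_b .
\]

For the other trace, use the pairing to write $\mathcal End\,\cE=\cE^\vee\otimes\cE^\vee\otimes L$. Then $*$ is $\epsilon$ times the exchange of the first two factors. The map $\sigma\mapsto\varphi^a\sigma\varphi^b$ becomes $(\varphi^\vee)^b\otimes(-\varphi^\vee)^a$. The trace of $f\otimes g$ composed with the exchange is $\tr(fg)$. So \eqref{eq-rr} gives
\[
\tr(\Theta\circ*)=\epsilon\sum_{a=0}^k(-1)^a\int_X\beta\td(X)\ch(L)\,\tr(e^{-2\at_X}\varphi^k).
\]
The alternating sum is $1$, since $k$ is even, and the last trace is $\psi^{-2}P_k$.
\end{proof}

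\subsection{Lifting to flags}

The vector field $\xi$ need not lift to $\cF$, because $\beta$ acts on $\cV$ and need not preserve a flag. We impose this as a derived equation. Its Euler class will be the factor $e(T_\pi)$ of Construction~\ref{cons}.

The element $x=u\beta$ is a function of degree zero on $X\times B$. It makes $\cV$ a family of $\bC[x]$-modules over $\cM\times B$, and so defines a morphism $\cM\times B\to[\gl_v/\GL_v]$. Let $\mathsf B\subset\GL_v$ be the Borel subgroup, with Lie algebra $\fb$. Let $\cG$ be the open part of
\[
(\cM\times B)\times_{[\gl_v/\GL_v]}[\fb/\mathsf B]
\]
lying over $\cF^\lambda$.

This is the zero locus in $\cF^\lambda\times B$ of a section of $T_\pi$ that vanishes at $u=0$. Therefore $\cG\to B$ is quasi-smooth of relative dimension $d$, and
\begin{equation}\label{eq-G}
[\cG_0]_\virt=e(T_\pi)\cap[\cF^\lambda]_\virt.
\end{equation}
By Lemma~\ref{lem-emb}, Proposition~\ref{prop-int} applies to $\cG$. We also write $\pi$ for the map $\cG\to\cM$.

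\begin{lemma}\label{lem-lift}
There is a vector field $\tilde\xi$ on $\cG$, relative to $B$, such that $\dv\tilde\xi=u\,\pi^*\dv\xi$, and $\tilde\xi(\pi^*f)=u\,\pi^*\xi(f)$ for all functions $f$ on $\cM$.
\end{lemma}

\begin{proof}
The shifted tangent complexes of $[\gl_v/\GL_v]$ and $[\fb/\mathsf B]$ are the dg-algebras $\gl_v[\theta]$ and $\fb[\theta]$. Here $\theta$ has degree one, $\theta^2=0$, and the differential is $\theta[x,-]$. On both, the formula $\varphi\mapsto x\varphi^{k+1}$ defines a vector field, and the inclusion intertwines the two.

The tangent map of $\cM\times B\to[\gl_v/\GL_v]$ is the restriction to $\fg$ of the homomorphism of $\bC[x]$-algebras
\[
A\otimes R\longrightarrow R\mathrm{End}_{\bC[x]}(\cV)\simeq\gl_v[\theta].
\]
It therefore intertwines $u\xi=x\varphi^{k+1}$ with the vector field above, up to a homotopy. Choose such a homotopy. The shifted tangent complex of $\cG$ over $B$ is
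\[
\tilde\fg=\fg\times_{\gl_v[\theta]}\fb[\theta].
\]
Its universal property gives a map $\tilde\xi\colon\Sym^{k+1}\tilde\fg\to\tilde\fg$ compatible with all three vector fields. This proves the formula for $\tilde\xi(\pi^*f)$.

Differentiating gives an endomorphism of this cartesian square, with coefficients in $\Sym^k\tilde\fg^\vee$. By additivity of traces, $u\,\pi^*\dv\xi-\dv\tilde\xi$ is the trace of
\[
\sigma\longmapsto x\sum_{a+b=k}\varphi^a\sigma\varphi^b\qquad\text{on }(\gl_v/\fb)[\theta].
\]
This operator is $\bC[\theta]$-linear. Its diagonal blocks on $\gl_v/\fb$ and on $\theta\,(\gl_v/\fb)$ are therefore equal. These summands have opposite parity, so the trace is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-vir}]
Put $D'=\mathsf L_k(\beta)D$. By~\eqref{eq-leib} and Lemmas~\ref{lem-xi} and~\ref{lem-lift},
\[
u\,\pi^*D'=\dv(\tilde\xi\cdot\pi^*D).
\]
Lemma~\ref{lem-c}(i) gives $u\cdot\rho\,c(\pi^*D')=0$ in $R$. So the constant term $\rho_0\,c(\pi^*D')$ vanishes.

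Every product of $l$ descendents is a linear combination of classes $\int_{X^l}\gamma\ch(F)$. Here $F$ is a tensor product of Schur functors of the $l$ copies of $\cE$, and Adams operations separate the degrees. The same combination works for both kinds of Chern character. Hence \eqref{eq-int} and~\eqref{eq-G} give
\[
0=\rho_0\,c(\pi^*D')=\int_{[\cG_0]_\virt}\pi^*D'=v!\int_{[\cM]}\mathsf L_k(\beta)D.\qedhere
\]
\end{proof}

\end{document}
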